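# Optimal Online Multiplication and Convolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clifford and Jalsenius proved that online multiplication and online convolution need Ω((δ/w) log n) cell probes per δ-bit symbol, where w is the word size. Whether an algorithm that pays for its computation can match this bound was left open. We give a deterministic word-RAM algorithm that matches it in the worst case, for multiplication in every base and for convolution whenever δ = Ω(log n). In particular, a word RAM can multiply binary integers in real time. On multitape Turing machines we multiply N-bit integers online in time $N\log N\cdot2^{O(\log^*N)}$. This is within a factor $2^{O(\log^*N)}$ of the 1974 lower bound of Paterson, Fischer and Meyer.

## 1. Introduction

Logarithms are to base 2, and $[k]=\{0,\dots,k-1\}$.

In *online multiplication*, the base-$q$ digits of two $n$-digit integers arrive in pairs, least significant first. Digit $t$ of the product must be output before pair $t+1$ arrives.

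In *online convolution*, a vector $V\in[q]^n$ is given and symbols from $[q]$ arrive one at a time. After each arrival we output the inner product, modulo $q$, of $V$ with the last $n$ symbols (initially zeros).

In both problems we write $\delta=\log q$.

### Previous results

**Lower bounds.** Improving on Cook and Aanderaa [CA], Paterson, Fischer and Meyer [PFM] proved that multiplying $N$-bit integers online takes $\Omega(N\log N)$ steps on a multitape Turing machine. Clifford and Jalsenius [CJ] proved that both problems need $\Omega((\delta/w)\log n)$ amortised probes per symbol in the cell-probe model with $w$-bit cells, even with randomisation. Their bound is tight when computation is free.

**Upper bounds.** Fischer and Stockmeyer [FS] showed how to make offline multiplication online at the cost of a logarithmic factor. On the word RAM this gives $O(\log^2n)$ time per word-sized digit. The same bound holds for convolution, in the worst case [CEPP]. Van der Hoeven [vdH1, vdH2] reduced the overhead to $e^{O(\sqrt{\log\log n})}$ in the amortised sense. His bound $N\log N\,e^{O(\sqrt{\log\log N})}$ is the best one we know of for online integer multiplication; see [HH2, §1.4].

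Offline, $O(N\log N)$ steps suffice [HH1], and a 2026 preprint [OAI] announces $O(N(\log N)^{1-\kappa})$ for a constant $\kappa>0$. We do not use the latter result.

The gap in the RAM model is raised in [CJ, §1.1] and again in [CJS], where the problem of improving the upper bound is dated to 1973.

### New results

Our word RAM has $w\ge\log n$ and supports addition, subtraction, multiplication, integer division, shifts and bitwise operations. Integers and addresses of $O(w)$ bits are handled in constant time.

**Theorem 1.** *Let $q\ge2$ and $\delta=\log q=O(w)$. After $w^{O(1)}$ preprocessing that depends only on $n,q,w$, a deterministic word RAM can perform:*

*(a) online multiplication in worst-case time $O\big(1+\frac{\delta}{w}\log n\big)$ per digit;*

*(b) online convolution in worst-case time $O\big(1+\frac{\delta+\log n}{w}\log n\big)$ per symbol, even if the exact integer inner products are required.*

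By [CJ, CJS], part (a) is optimal for every $\delta$, and part (b) is optimal for $\delta=\Omega(\log n)$. So for word-sized symbols both problems have complexity $\Theta(\log n)$ per symbol. For $q=2$, part (a) gives constant worst-case time per bit.

**Theorem 2.** *There is a deterministic multitape Turing machine that multiplies binary integers online and, for every $N$, outputs the first $N$ bits of the product within $N\log N\cdot2^{O(\log^*N)}$ steps.*

Two gaps remain. One is the factor $2^{O(\log^*N)}$ in Theorem 2. The other is convolution modulo $q$ when $\delta=o(\log n)$. We have made no attempt to optimise constants.

### Method

Like [FS] and [vdH1], we cut the inputs into blocks at geometrically growing scales. As in [vdH1], consecutive scales differ by a large factor $R$. After a Fourier transform, each scale becomes a family of online convolutions of length $O(R)$. The bottleneck is that every scale needs its own transforms, at a cost of $O(\log n)$ per symbol.

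We never compute a long transform from scratch. The oversampled spectrum of a block is obtained from the spectra of its sub-blocks by local interpolation, and the adjoint map carries results back down. At precision $p$, with $R\approx\sqrt p$, a change of scale costs $O(\log p)$ per symbol. There are $O(\log n/\log p)$ scales, so the total is $O(\log n)$.

Interpolating upwards and applying the adjoint downwards is an idea from multilevel and butterfly algorithms for oscillatory kernels [Br, SC, CDY]. Local resampling is also used, for a different purpose, in [HH1].

It remains to solve the short convolutions. On the RAM we use a second, exact hierarchy, packed into words along a Fibonacci lattice. On the Turing machine we recurse on exponentially smaller instances, in the style of Fürer [Fü].

We use two standard facts.

**(F1)** Consider two polynomials of length $k\le p^{O(1)}$ with $O(p)$-bit Gaussian integer coefficients. On a word RAM with $w=\Theta(p)$, they can be multiplied exactly in time $O(k\log p)$ after $p^{O(1)}$ preprocessing, by a fixed-point FFT [Kn, §4.3.3]. On a Turing machine they can be multiplied in time $O(kp\log p)$, by Kronecker substitution and [HH1].

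**(F2)** A Turing machine can transpose an $a\times b$ array of $p$-bit entries in time $O(abp\log(2\min(a,b)))$ [BGS, Lemma 18].

## 2. A pipeline for online convolution

All our algorithms solve the following problem over a commutative ring.

> **Conv($n$).** At step $t=0,1,2,\dots$ we receive $x_t$ and $h_t$, with the promise that $h_t=0$ for $t\ge n$. Before the next step we must output $y_t=\sum_{i+j=t}x_ih_j$.

We write Conv($n,p$) for the case of integer inputs of absolute value less than $2^p$.

Fix an integer $R\ge2$ and put $B_s=R^s$. Let $S\ge0$ be the least integer with $4B_S\ge n$. For each *level* $s\in[S]$, define the *blocks*
$$x_{s,a}=\sum_{i\in[B_s]}x_{aB_s+i}\,z^i,\qquad h_{s,a}=\sum_{i\in[B_s]}h_{aB_s+i}\,z^i .$$
A block at level $s>0$ consists of $R$ *sub-blocks* at level $s-1$.

Level $s$ is responsible for the products $x_ih_j$ with $4B_s\le\min(i,j)<4B_{s+1}$. Their contribution to $\sum_t y_tz^t$ is $\sum_bz^{bB_s}g_{s,b}$, where
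$$g_{s,b}=\sum_{(a,d)\in I_b}x_{s,a}h_{s,d},\qquad I_b=\{(a,d):a+d=b,\ 4\le\min(a,d)<4R\}.$$
We have $|I_b|\le8(R-1)$, and $g_{s,b}=0$ for $b<8$. Write $g_{s,b}=g^{\rm lo}_{s,b}+z^{B_s}g^{\rm hi}_{s,b}$ with both parts of degree less than $B_s$.

Let $f_{s,b}$ be block number $b$, of length $B_s$, of the total contribution of all levels $s'\ge s$. Then $f_{S,b}=0$ for all $b$, and $f_{s,b}=0$ for $b<8$. Moreover,
$$f_{s,b}=g^{\rm lo}_{s,b}+g^{\rm hi}_{s,b-1}+\big(\text{sub-block number }b\bmod R\text{ of }f_{s+1,\lfloor b/R\rfloor}\big).\tag{1}$$
Products with $\min(i,j)\ge4B_S$ vanish, so
$$y_t=f_{0,t}+\sum_{i+j=t,\ \min(i,j)<4}x_ih_j.\tag{2}$$
The last sum has at most eight terms and is computed directly.

Each level stores its polynomials in a representation to be chosen later. For $s\in[S]$ and $a\ge0$, **job $(s,a)$** has four parts.

1. *Up.* Obtain the representations of $x_{s,a}$ and $h_{s,a}$ from those of their sub-blocks, or from the input if $s=0$.
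2. *Multiply.* Compute $g_{s,a+4}$. This uses only blocks with index at most $a$.
3. *Add.* Compute $f_{s,a+4}$ by (1).
4. *Down.* Convert $f_{s,a+4}$ into level-$(s-1)$ representations of its sub-blocks, or into a ring element if $s=0$.

**Lemma 3.** *Suppose each job $(s,a)$ is executed during the steps $t$ with $(a+2)B_s\le t<(a+3)B_s$. Then everything it needs is available before this window begins, and $f_{0,t}$ is known before step $t$.*

*Proof.* The jobs of one level run in order. If $s=0$, the inputs of the job arrived at step $a$. If $s>0$, its last sub-block is treated by job $(s-1,aR+R-1)$, which ends before step $(aR+R+2)B_{s-1}\le(a+2)B_s$.

The job also needs a sub-block of $f_{s+1,c}$, where $c=\lfloor(a+4)/R\rfloor$. This is zero if $c<4$ or $s+1=S$. Otherwise it is produced by job $(s+1,c-4)$, which ends before step
$$(c-1)B_{s+1}\le(a+4-R)B_s\le(a+2)B_s.$$
Finally, $f_{0,t}$ is zero for $t<4$ and is otherwise computed at step $t-2$. ∎

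On a RAM we spread each job evenly over its window. If the jobs at level $s$ take time $O(\tau B_s)$, that level then costs $O(\tau)$ per step in the worst case. Data passed between levels is kept in circular buffers.

## 3. Changing scale in the frequency domain

Put $e(\theta)=\exp(2\pi\mathrm i\theta)$, and let $\langle\theta\rangle$ be the distance from $\theta$ to the nearest integer. We write $\|\cdot\|$ for the maximum norm and its induced operator norm, and $^*$ for the conjugate transpose.

Identify $\mathbb C^B$ with the polynomials of degree less than $B$. Define the twice oversampled Fourier transform $E_B:\mathbb C^B\to\mathbb C^{2B}$ by
$$(E_Bf)_j=f\big(e(\tfrac j{2B})\big),\qquad j\in[2B].$$
Oversampling makes interpolation almost local.

**Lemma 4.** *For all integers $B,m\ge1$ there is a trigonometric polynomial $\kappa$ of period 1 such that*

*(i) $f(e(\theta))=\sum_{j\in[2B]}\kappa(\theta-\frac j{2B})\,(E_Bf)_j$ whenever $\deg f<B$;*

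*(ii) $|\kappa(\theta)|\le1$ for all $\theta$, and $|\kappa(\theta)|\le2^{-m}$ if $\langle\theta\rangle\ge m/B$.*

*Proof.* Let $a=\lceil B/m\rceil$ and $\Delta=m(a-1)<B$. Put
$$\varphi(z)=\Big(\frac{1+z+\dots+z^{a-1}}a\Big)^m,\qquad\psi(z)=\varphi(z)\sum_{t=-\Delta}^{B-1}z^t,\qquad\kappa(\theta)=\frac{\psi(e(\theta))}{2B}.$$
The polynomial $\varphi$ has degree $\Delta$ and its coefficients sum to 1. Hence the coefficient $\psi_t$ equals 1 for $t\in[B]$, and it vanishes unless $-B<t<2B$. For $k\in[B]$ it follows that
$$\sum_{j\in[2B]}\kappa\big(\theta-\tfrac j{2B}\big)\,e\big(\tfrac{kj}{2B}\big)=\sum_{t\equiv k\ (\mathrm{mod}\ 2B)}\psi_t\,e(t\theta)=e(k\theta).$$
This proves (i) by linearity.

Since $B+\Delta<2B$, we have $|\kappa(\theta)|\le|\varphi(e(\theta))|\le1$. Also
$$|\varphi(e(\theta))|\le(a|\sin\pi\theta|)^{-m}\le(2a\langle\theta\rangle)^{-m}.$$
This is at most $2^{-m}$ when $\langle\theta\rangle\ge m/B$, because $m/B\ge1/a$. ∎

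Define a square matrix $U$ of order $2RB$, with rows $i\in[2RB]$ and columns $(b,j)\in[R]\times[2B]$, by
$$U_{i,(b,j)}=e\Big(\frac{bi}{2R}\Big)\,\kappa\Big(\frac i{2RB}-\frac j{2B}\Big).$$

**Lemma 5.** *Suppose $2\le R\le m$ and $2B\le2^m$.*

*(a) $E_{RB}=U\cdot\mathrm{diag}(E_B,\dots,E_B)$, and hence $E_{RB}^*=\mathrm{diag}(E_B^*,\dots,E_B^*)\cdot U^*$.*

*(b) $\|U\|\le5mR$ and $\|U^*\|\le5mR$.*

*(c) There is a matrix $\tilde U$ over $2^{-4m}\mathbb Z[\mathrm i]$, with entries within $8\cdot2^{-m}$ of those of $U$, for which the following holds. If $v$ has $O(m)$-bit Gaussian integer entries, then $\tilde Uv$ and $\tilde U^*v$ can be computed exactly in time $O(RB\log m)$ on a word RAM with $w=\Theta(m)$, and in time $O(RBm\log m)$ on a Turing machine. The matrix is specified by a table of $O(R\min(B,m))$ constants, computable in time $m^{O(1)}$.*

*Proof.* (a) Write a polynomial of degree less than $RB$ as $\sum_{b\in[R]}z^{bB}f_b(z)$ with $\deg f_b<B$. At $z=e(\frac i{2RB})$ we have $z^{bB}=e(\frac{bi}{2R})$. Now apply Lemma 4(i) to each $f_b$.

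(b) In any row or column, at most $4mR$ entries have a kernel argument $\theta$ with $\langle\theta\rangle<m/B$. These entries have modulus at most 1. The moduli of the other entries sum to at most $2RB\cdot2^{-m}\le R$.

(c) Write $i=r+2Rk$ with $r\in[2R]$ and $k\in[B]$. For $l\in\mathbb Z/2B\mathbb Z$ put $\kappa_r(l)=\kappa(\frac r{2RB}+\frac l{2B})$. Bluestein's identity [Bl], $2br=b^2-(r-b)^2+r^2$, gives
$$U_{i,(b,j)}=\kappa_r(2k-j)\cdot e\Big(\frac{r^2}{4R}\Big)\cdot e\Big(-\frac{(r-b)^2}{4R}\Big)\cdot e\Big(\frac{b^2}{4R}\Big).\tag{3}$$

Define $\tilde U$ by replacing each of the four factors with an element of $2^{-m}\mathbb Z[\mathrm i]$ within distance $2^{-m}$ of it. Whenever the kernel argument satisfies $\langle\theta\rangle\ge m/B$, we replace the first factor with 0, as Lemma 4(ii) allows. Each entry changes by at most $(1+2^{-m})^4-1\le8\cdot2^{-m}$. Each rounded kernel $\tilde\kappa_r$ is supported on a cyclic interval of length $\lambda=\min(2B,4m)$.

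The table has the stated size. It can be computed in time $m^{O(1)}$ by evaluating the geometric sums in $\kappa$ by repeated doubling, since $\log B\le m$.

To apply $\tilde U$, read (3) from right to left.

1. For each $j\in[2B]$, the last three factors map $(v_{b,j})_{b\in[R]}$ to a vector $(u_{r,j})_{r\in[2R]}$. This takes two diagonal scalings and one polynomial product of length $O(R)$.
2. For each $r\in[2R]$, compute the cyclic convolution of $(u_{r,j})_j$ with $\tilde\kappa_r$ and keep the even positions. Cutting the vector into pieces of length $\lambda$ reduces this to $\lceil2B/\lambda\rceil$ polynomial products of length $\lambda$, followed by $O(B)$ additions.

All numbers have $O(m)$ bits, so (F1) gives the stated times. A Turing machine also needs $O(1)$ transpositions of arrays with one side at most $2R$, which (F2) covers. For $\tilde U^*$ we apply the adjoints of the same operations in reverse order. These are again scalings and convolutions of the same sizes, together with an insertion of zeros. ∎

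## 4. Reduction to short convolutions

**Proposition 6.** *Let $p\ge2^{16}$ and $n\le2^p$. Let $R$ be the power of two with $\sqrt p\le R<2\sqrt p$, and let $m=40p$. The pipeline of Section 2 solves Conv($n,p$) exactly, with each job at level $s$ consisting of:*

- *at most three applications of a matrix $\tilde U$ or $\tilde U^*$ of order $2B_s$, to vectors of $O(p)$-bit numbers;*
- *$O(B_s)$ additions, shifts and roundings of $O(p)$-bit numbers;*
- *at most one step of each of $16B_s$ instances of Conv($4R,43p$) that belong to level $s$.*

*Proof.* We first describe the algorithm in exact complex arithmetic. For $1\le s<S$, let $U_s$ be the matrix $U$ for $B=B_{s-1}$.

**Up.** Represent input blocks by $X_{s,a}=E_{B_s}x_{s,a}$ and $H_{s,a}=E_{B_s}h_{s,a}$. Thus $X_{0,a}=(x_a,x_a)$. By Lemma 5(a), $X_{s,a}$ is $U_s$ applied to the concatenated representations of its sub-blocks. The same holds for $H_{s,a}$.

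**Multiply.** The values of $g_{s,b}$ at the $2B_s$-th roots of unity are
$$G_{s,b}[j]=\sum_{(a,d)\in I_b}X_{s,a}[j]\,H_{s,d}[j].$$
Split $I_b$ into the pairs with $a\ge4$ and $4\le d<4R$, and the pairs with $d\ge4R$ and $4\le a<4R$. This shows that, for fixed $j$, the number $G_{s,b}[j]$ is the sum of the outputs at step $b-8$ of two instances of Conv($4R$). At step $a-4$ these instances receive, respectively, the pairs
$$\big(X_{s,a}[j],\ \mathbf 1_{a<4R}\,H_{s,a}[j]\big)\qquad\text{and}\qquad\big(\mathbf 1_{a\ge4R}\,H_{s,a}[j],\ \mathbf 1_{a<4R}\,X_{s,a}[j]\big).$$
So for $a\ge4$, job $(s,a)$ obtains $G_{s,a+4}$ by advancing each instance one step. For $a<4$ this vector is zero. A complex instance amounts to four real ones, so there are $2B_s\cdot2\cdot4=16B_s$ real instances.

**Add and Down.** Represent $f_{s,b}$ by a vector $F_{s,b}$ with $E_{B_s}^*F_{s,b}=f_{s,b}$. Such a vector is not unique, and we take
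$$F_{s,b}[j]=\frac{G_{s,b}[j]+(-1)^jG_{s,b-1}[j]}{2B_s}+\big(U_{s+1}^*F_{s+1,\lfloor b/R\rfloor}\big)_{(b\bmod R,\;j)},\tag{4}$$
omitting the second term when $s=S-1$.

We check this by downward induction on $s$. Since $\deg g_{s,b}<2B_s$, Fourier inversion shows that $E_{B_s}^*$ maps the first term of (4) to $g^{\rm lo}_{s,b}+g^{\rm hi}_{s,b-1}$. By the adjoint identity in Lemma 5(a), it maps the second term to the sub-block appearing in (1). Hence $F_{s,b}$ represents $f_{s,b}$. In particular $f_{0,t}=F_{0,t}[0]+F_{0,t}[1]$.

**Finite precision.** Put $Q=2^p$ and $\varepsilon=2^{-m}=Q^{-40}$. The actual algorithm uses $\tilde U_s$ in place of $U_s$. After each application of $\tilde U_s$ or $\tilde U_s^*$, and after the division in (4), it rounds to the nearest point of $\varepsilon\mathbb Z[\mathrm i]$. The short convolutions are computed exactly, on the rounded inputs scaled by $2^m$.

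Since $R\ge256$ and $p\le R^2$, our parameters satisfy
$$24R\le Q,\qquad5mR+1\le R^4,\qquad4B_s<Q\ \text{ for }s<S.$$
Hence $R^S\le Q^2$, and
$$\sum_{k<S}R^{4k}\le R^{4S}\le Q^8.\tag{5}$$

The exact vectors satisfy $\|X_{s,a}\|,\|H_{s,a}\|\le Q^2$ and $\|G_{s,b}\|\le8RQ^4\le Q^5$. By (4), Lemma 5(b) and (5), they also satisfy $\|F_{s,b}\|\le Q^{13}$.

By Lemma 5(c), both $\tilde U_s-U_s$ and its adjoint have norm at most $16B_s\varepsilon\le4Q\varepsilon\le1$. So $\tilde U_s$ and $\tilde U_s^*$ have norm at most $R^4$. Suppose a vector of norm at most $Q^{13}$ is known with error $\eta$. After one change of scale and one rounding, the error is at most
$$R^4\eta+4Q\varepsilon\cdot Q^{13}+\varepsilon\le R^4\eta+Q^{15}\varepsilon.\tag{6}$$

Level 0 receives its inputs exactly. By (5) and (6), every $X_{s,a}$ and $H_{s,a}$ has error at most $Q^{23}\varepsilon\le1$. Every $G_{s,b}$ therefore has error at most $8R\cdot3Q^2\cdot Q^{23}\varepsilon\le Q^{26}\varepsilon$.

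Let $\eta_s$ be the supremum over $b$ of the error in $F_{s,b}$, with $\eta_S=0$. By (4) and (6),
$$\eta_s\le R^4\eta_{s+1}+Q^{27}\varepsilon.$$
So $\eta_0\le Q^{35}\varepsilon=Q^{-5}$. The integer $f_{0,t}$ is thus known to within $2Q^{-5}<\frac12$, and rounding recovers it. None of these bounds depends on $t$.

Finally, all numbers in the computation have $O(p)$ bits. The scaled inputs of the short convolutions have absolute value at most $2^m(Q^2+1)<2^{43p}$. ∎

## 5. The word RAM

We must solve Conv($k,O(w)$), for $k=O(\sqrt w)$, in time $O(\log k)$ per step. We use the pipeline with $R=2$ and spend constant time per step on each level.

The data will be bivariate polynomials that fit in $O(1)$ words. Their shape changes from level to level, and we cannot afford to repack them. The next lemma gives one packing that serves all shapes. This property of Fibonacci lattices is known (see [CLRS]), and we include a proof.

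**Lemma 7.** *Let $\gamma<\nu$ be consecutive Fibonacci numbers. The map $(i,j)\mapsto(\gamma i+j)\bmod\nu$ is injective on every box $[a]\times[b]$ with $ab\le\nu/4$.*

*Proof.* Otherwise $\gamma i+j=l\nu$ for some integer $l$ and some $(i,j)\ne(0,0)$ with $|i|<a$ and $|j|<b$. Then $(i,l)\ne(0,0)$. Since $\sqrt5$ is irrational, $i^2-il-l^2$ is a nonzero integer. Cassini's identity $\nu^2-\nu\gamma-\gamma^2=\pm1$ gives
$$\nu^2(i^2-il-l^2)=\pm i^2-(\nu+2\gamma)ij-j^2.$$
The right side has absolute value at most $\nu^2/16+3\nu^2/4+\nu^2/16<\nu^2$, a contradiction. ∎

**Lemma 8.** *Let $2\le k=O(\sqrt w)$ and $P=O(w)$. After $w^{O(1)}$ preprocessing, Conv($k,P$) can be solved in worst-case time $O(\log k)$ per step.*

*Proof.* By running four instances on positive and negative parts, we may assume that the inputs are nonnegative.

**The ring.** Let $D$ be the power of two with $k\le D<2k$, and let $\beta=\lceil2P/D\rceil$. Write each input $x$ as $\hat x(2^\beta)$, where $\hat x\in\mathbb Z[u]$ has degree less than $D/2$ and coefficients in $[2^\beta]$. Let $c$ be the least multiple of $D$ with $c\ge2\beta+2\log D+6$, and put $M=2^c+1$.

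A sum of at most $k$ products $\hat x\hat h$ has degree less than $D$ and coefficients in $[M]$. It therefore suffices to compute $f_{0,t}$ over the ring
$$\mathcal A=(\mathbb Z/M)[u]/(u^D-1)$$
and then evaluate at $u=2^\beta$. The element $\omega=2^{2c/D}$ of $\mathbb Z/M$ satisfies $\omega^{D/2}=-1$.

**Tiles.** Choose consecutive Fibonacci numbers $\gamma<\nu$ with $16D\le\nu<32D$. A *tile* is a polynomial in $(\mathbb Z/M)[z,u]$ whose exponents lie in a specified box of area at most $4D$. We store its image under the ring homomorphism
$$(\mathbb Z/M)[z,u]\to(\mathbb Z/M)[v]/(v^\nu-1),\qquad z\mapsto v^\gamma,\quad u\mapsto v.$$
The image is stored as an integer with $\nu$ fields of $3c$ bits, each holding a residue in $[M]$. This integer has $3c\nu=O(P+D^2)=O(w)$ bits. By Lemma 7, distinct monomials of the box occupy distinct fields. So the part of a tile lying in a given sub-box can be extracted with one mask.

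Sums and products in $(\mathbb Z/M)[v]/(v^\nu-1)$ take constant time, as follows.

1. Add or multiply the two integers, and add the upper $\nu$ fields onto the lower $\nu$. No field overflows, because $\nu2^{2c}<2^{3c}$.
2. Using masks and shifts, replace every field $a_0+2^ca_1+2^{2c}a_2$, where $a_i\in[2^c]$, by the congruent value $a_0+a_2+M-a_1\in[3M]$.
3. Twice, subtract $M$ from all fields that are at least $M$. These fields are found simultaneously by adding $2^{c+2}-M$ to each field and masking bit $c+2$.

Multiplying by a scalar, and multiplying or dividing by a monomial, are special cases.

**The pipeline.** Take $R=2$. At level $s$ put $B=2^s\le D$ and $L=D/B$. A polynomial in $\mathcal A[z]$ of degree less than $B$ is represented by its residues modulo $u^L-\omega^{Lr}$ for $r\in[B]$. These are $B$ tiles with box $[B]\times[L]$.

Let $s>0$, $r\in[B/2]$ and $\xi=\omega^{Lr}$. Modulus number $r$ of level $s-1$ factors as
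$$u^{2L}-\xi^2=(u^L-\xi)(u^L+\xi).$$
The two factors are moduli number $r$ and $r+B/2$ of level $s$.

- *Up.* Let $f'$ and $f''$ be the $r$-th tiles of the two sub-blocks. Form $f'+z^{B/2}f''$, a tile with box $[B]\times[2L]$. Split it as $f_0+u^Lf_1$ and output $f_0\pm\xi f_1$.
- *Down.* Invert these operations. This is possible because $2$ and $\xi$ are units modulo $M$.
- *Multiply and Add.* For each $r\in[B]$, add the $|I_b|\le8$ products of tiles. The result has box $[2B]\times[2L]$, of area $4D$. Split it as $g_0+u^Lg_1$ and replace it by $g_0+\omega^{Lr}g_1$. Split this into its low and high halves in $z$, and apply (1).

All masks and scalars are precomputed. A job at level $s$ then takes time $O(B)$, so the fewer than $\log k$ levels cost $O(\log k)$ per step in total.

**Conversions.** At level 0 there is a single tile, with the coefficient of $u^j$ in field $j$. We evaluate it at $u=2^\beta$ in $\log D$ rounds. After round $\rho$, each aligned group of $2^\rho$ fields holds the integer $\sum_{j<2^\rho}a_j2^{\beta j}$, where the $a_j$ are the original contents of that group. This integer fits in the group because $\beta\le3c$. One round merges all adjacent pairs of groups with $O(1)$ masks, shifts and additions.

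The same rounds in reverse order split an input $x$ into the coefficients of $\hat x$. The conversions add $O(\log k)$ per step. ∎

**Proposition 9.** *Let $n\ge2$ and $p=O(w)$. After $w^{O(1)}$ preprocessing, Conv($n,p$) can be solved in worst-case time $O(\log n)$ per step.*

*Proof.* Increase $p$ if necessary so that $p\ge\max(w,2^{16})$. Then $p=\Theta(w)$ and $n\le2^p$. Take $R$ as in Proposition 6. If $n\le4R$, use Lemma 8.

Otherwise use Proposition 6, with $S=O(\log n/\log p)$ levels, and solve the short instances by Lemma 8. These instances share one set of tables, and each is set up when it is first used. By Lemmas 5 and 8, a job at level $s$ takes time $O(B_s\log p)$. By Lemma 3, the worst-case time per step is $O(S\log p)=O(\log n)$. ∎

**Proof of Theorem 1.** (a) We prove slightly more: the first operand may be an unbounded stream of digits, provided the second has at most $n$ digits.

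Let $\ell=\max(1,\lfloor w/\delta\rfloor)$. Group the digits $\ell$ at a time, obtaining digits $\xi_a$ and $\eta_a$ of the two operands in base $q^\ell=2^{O(w)}$. Define the column sums and carries
$$c_b=\sum_{a+d=b}\xi_a\eta_d,\qquad\rho_0=0,\qquad\rho_{b+1}=\lfloor(c_b+\rho_b)/q^\ell\rfloor.$$
We have $c_b\le nq^{2\ell}$ and $\rho_b\le2nq^\ell$, so these numbers have $O(w)$ bits. Group $b$ of the product is $(c_b+\rho_b)\bmod q^\ell$.

The terms of $c_b$ with $\min(a,d)\ge2$ sum to the output at step $b-4$ of Conv($n$) on the streams $(\xi_{a+2})_a$ and $(\eta_{d+2})_d$. That step needs only the groups up to number $b-2$. We execute it by Proposition 9 while group $b-1$ is arriving. This costs $O(1+(\log n)/\ell)=O(1+(\delta/w)\log n)$ per digit.

At most four terms of $c_b$ remain. When digit $r\in[\ell]$ of group $b$ arrives, we evaluate $c_b+\rho_b$ in constant time, with the unknown digits of $\xi_b$ and $\eta_b$ set to zero. The result is correct modulo $q^{r+1}$, so it determines the required output digit. At the end of the group the value is exact and gives $\rho_{b+1}$.

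(b) Put $h_j=V[n-1-j]$ for $j\in[n]$. Regard the $h_j$ and the stream symbols as digits in base $nq^2$. Every inner product is less than this base, so no carries occur, and the digits of the product are exactly the inner products. Apply (a) with digit size $2\delta+\log n=O(w)$. ∎

## 6. Multitape Turing machines

We apply Proposition 6 recursively. The additional difficulty is head movement, which we control by running many instances in lockstep.

Call $(n,p)$ *admissible* if $2^{p/4}\le n\le2^p$. The procedure Batch($n,p,K$) runs $K$ instances of Conv($n,p$). Each call receives a list of $K$ input pairs on a work tape and returns the list of $K$ outputs.

Between calls, all data of the procedure lie in an interval of one *storage tape*. At the beginning and end of each call, the storage head is at the left end of this interval, its *home*. A fixed number of work tapes, used as stacks, hold arguments and temporary data.

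For now we allow the storage tape to have many tracks. A procedure at recursion depth $j$ uses tracks $3j,3j+1,3j+2$ and leaves the higher tracks to its subroutines.

**Lemma 10.** *There are a constant $A$ and a function $\Gamma(p)=2^{O(\log^*p)}$ such that, for admissible $(n,p)$, the procedure Batch($n,p,K$) can be implemented with the following bounds.*

- *Its recursion depth is $O(\log^*p)$.*
- *Its storage interval has length at most $AKnp^2$.*
- *Its initialisation and first $T$ calls take at most $\Gamma(p)Kp^2(T+n)$ steps.*

*Proof.* Let $p_0\ge2^{16}$ be a large constant. If $p\le p_0$ then $n$ is bounded, and direct evaluation takes $O(K)$ space and $O(K)$ time per call.

For $p>p_0$ we use Proposition 6. We execute job $(s,a)$, for all $K$ instances, entirely within step $(a+2)B_s$, as Lemma 3 permits. Put
$$p'=\lceil2\log p\rceil,\qquad\ell=\lceil43p/p'\rceil,\qquad n'=8R\ell.$$
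For $p_0$ large we have $p\le n'\le p^2$, so $(n',p')$ is admissible. Also $S=O(p/p')$, $\ell p'=O(p)$ and $n'p'=O(Rp)$.

**The short convolutions.** We reduce Conv($4R,43p$) to Conv($n',p'$). Write each input as $\hat x(2^{p'})$, where $\hat x\in\mathbb Z[u]$ has $\ell$ coefficients of absolute value less than $2^{p'}$. Feed in these $\ell$ coefficients, followed by $\ell$ zeros. The second stream then vanishes from position $4R\cdot2\ell=n'$ onwards.

Each product $\hat x_a\hat h_d$ has degree less than $2\ell$. So the outputs in positions $2\ell t,\dots,2\ell t+2\ell-1$ are the coefficients of $\sum_{a+d=t}\hat x_a\hat h_d$. They have $O(p')$ bits each, and evaluating this polynomial at $2^{p'}$ takes time $O(p)$.

Thus level $s$ owns one copy of Batch($n',p',16KB_s$), and each of its jobs calls that copy at most $2\ell$ times. Arranging the arguments and results takes two transpositions of arrays with one side $2\ell$.

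**Buffers.** A *record* at level $s$ holds $O(1)$ level-$s$ vectors for each of the $K$ instances. It occupies $Z_s=O(KB_sp)$ cells. A level $s<S-1$ must gather its records in groups of $R$ for level $s+1$. It must also consume, one at a time, the groups of $R$ records that level $s+1$ sends down.

The first task is done by a *collector*. It has consecutive slots for $1,2,4,\dots,R/2$ records and works like a binary counter. A new record is concatenated with the contents of the initial run of full slots. These slots are emptied and the result is placed in the first empty slot. If all slots were full, the $R$ records are delivered instead. The slot of size $2^i$ is reached once per $2^i$ insertions, at cost $O(2^iZ_s)$. So the collector uses $O(RZ_s)$ space and $O(Z_s\log R)$ amortised time per record.

The second task is done by a *dispenser*, which is the same process run backwards.

**Layout.** The storage interval begins with $O(Kp)$ cells that hold the inputs needed for (2) and a step counter. The counter stores only $t\bmod B_S$ and $\min(t,5B_S)$, which suffice for all control decisions. Next come segments for the levels $0,1,\dots,S-1$, in that order. Segment $s$ contains the following four objects on separate tracks, each starting at the left end of the segment:

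1. a header with the table for $\tilde U_s$ and $O(1)$ level-$s$ records;
2. the collector;
3. the dispenser;
4. the storage interval of the recursive procedure.

The header keeps the previous vector $G_{s,b-1}$. It also keeps the complete groups in transit from or to level $s-1$. Such a group has size $O(Z_s)$, and by the schedule only $O(1)$ of them are waiting at any time. The table also has size $O(Z_s)$.

By induction, and for $A\ge1$, segment $s$ has length
$$O(RZ_s)+16AKB_sn'p'^2=O(AKB_{s+1}pp').$$
The implied constant here does not depend on $A$ or $p_0$. Summing a geometric series shows that segment $s$ starts within distance $O(AKB_spp')$ of home.

Since $B_S\le nR$, the whole interval has length $O(AKnRpp')$. As $Rp'=o(p)$, this is at most $AKnp^2$ once $p_0$ is large enough. We then choose $A$ large enough to cover the cases $p\le p_0$.

**Time.** Apart from its recursive calls, a job at level $s$ incurs four kinds of cost.

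- Travelling to its segment and back costs $O(KB_spp')$.
- Arithmetic costs $O(KB_sp\log p)$, by Lemma 5(c) applied to one instance after another.
- Rearranging data costs $O(KB_sp\log p)$ by (F2). This covers the two transpositions above, and those that regroup $R$ records by instance or back.
- The collector and dispenser cost $O(KB_sp\log p)$, amortised.

Moving a group between segments $s$ and $s+1$ costs $O(KB_{s+1}pp')$ and happens $O(1)$ times per $B_{s+1}$ steps. In $T$ calls there are at most $T/B_s$ jobs at level $s$. So the total non-recursive cost is $O(SKpp'T)=O(Kp^2T)$.

Marking out the segments and computing the tables costs $O(Knp^2)+p^{O(1)}$. This is $O(Knp^2)$ because $n\ge2^{p/4}$.

By induction, the recursive procedures, including their initialisation, cost at most
$$\sum_{s<S}\Gamma(p')\cdot16KB_s\,p'^2\Big(\frac{2\ell T}{B_s}+n'\Big)=O\Big(\Gamma(p')Kpp'\sum_{s<S}(T+B_{s+1})\Big)=O\big(\Gamma(p')Kp^2(T+n)\big).$$
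The last equality uses $Sp'=O(p)$ and $B_Sp'\le nRp'=O(np)$.

We may therefore take $\Gamma(p)=C\cdot\Gamma(p')$ for $p>p_0$, where $C$ is a constant, and $\Gamma(p)$ equal to a constant at least 1 for $p\le p_0$. The map $p\mapsto\lceil2\log p\rceil$ reaches the base case after $O(\log^*p)$ iterations. This gives the bounds on $\Gamma$ and on the depth. ∎

The construction uses $O(\log^*p)$ tracks. We interleave them on one ordinary tape, and keep the number of tracks and the current depth in unary on separate tapes. This gives a machine with a fixed alphabet and a fixed number of tapes. The slowdown is $O(\log^*p)$, which we absorb into $\Gamma$.

**Proof of Theorem 2.** Suppose first that $N$ is known and large. Put $p=\lceil\log N\rceil$ and $n=\lceil N/p\rceil$, so that $(n,p)$ is admissible. Follow the proof of Theorem 1(a) with $q=2$ and groups of $p$ bits. The terms with $\min(a,d)\ge2$ are supplied by at most $n$ calls to Batch($n,p,1$). By Lemma 10 these cost
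$$O(\Gamma(p)\,p^2n)=N\log N\cdot2^{O(\log^*N)}.$$

During group $b$ we maintain the value of $c_b+\rho_b$ with the unknown bits set to zero. It is initialised in time $O(p^2)$ by schoolbook multiplication. Each new pair of bits changes it by $O(1)$ shifted $p$-bit numbers, which takes time $O(p)$. This work totals $O(N\log N)$.

If $N$ is not known, we store the input and run this algorithm with a guess for $N$, starting from a large constant. When the guess is exhausted, we double it, erase the other tapes, and replay the stored input without producing output. The costs of the successive runs are bounded by a geometric series, so the same bound holds for every $N$. ∎
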